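\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\pip}{\varphi}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

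\title[Prescribing harmonic measure on uniform domains]{Prescribing harmonic measure on uniform domains via a transformation of the measure}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Uniform domain, metric measure spaces, harmonic measure, Green function, Dirichlet problem, Wolff potential, doubling measures.}

\subjclass{Primary: 31E05; Secondary: 31B15, 35J25, 35J92, 30L99.}

\begin{abstract}
We determine which measures on the boundary of a uniform domain can be turned into harmonic measure by a density that is bounded away from zero and infinity. For $1<p<\infty$, and for domains carrying a doubling measure with a Poincar\'e inequality, every doubling boundary measure of codimension less than $p$ is exactly the $p$-harmonic measure of such a density. If the boundary is uniformly $p$-fat, then no other measures occur. In particular, every uniform domain in $\R^n$ with Ahlfors $s$-regular boundary, $s>n-2$, carries a uniformly elliptic operator $\dvg(a\nabla)$, with a smooth scalar coefficient, whose harmonic measure is the Hausdorff measure. On bounded domains the $L^q$ Dirichlet problem for this operator is solvable for all $q>1$. The proof transforms the measure of the domain so that the boundary becomes polar, and then inverts the potential of the boundary measure.
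\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Two measures on the boundary of a domain enter the study of the Dirichlet problem. One comes from the geometry, is typically a Hausdorff measure $\nu$, and is used to describe the boundary data. The other, the harmonic measure, comes from the equation and decides which data the solutions can see. For data of finite energy only the first is needed. Gibara, Korte and Shanmugalingam~\cite{GKS} solved the $p$-Dirichlet problem on unbounded uniform domains with bounded boundary for all data in a Besov class built from a codimensional measure $\nu$. Their tool is a conformal transformation that makes the domain bounded and leaves the $p$-energy unchanged.

To reach rougher data, such as functions in $L^q(\nu)$, one has to compare the two measures, and on rough boundaries the comparison usually fails. For the Laplacian, harmonic measure in the plane is carried by a set of dimension at most one~\cite{JW}, and in $\R^n$ it can be comparable to $\Ha^{n-1}$ only on rectifiable sets~\cite{Seven}. Rectifiability is also forced when the coefficients satisfy a Carleson measure condition~\cite{HMMTZ}.

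David and Mayboroda~\cite{DM} discovered that a bounded change of the operator can remove this obstruction. On the complement of the four-corner Cantor set they built a scalar coefficient $a\approx1$ for which the harmonic measure of $\dvg(a\nabla)$ is comparable to length. Perstneva~\cite{Per} did the same for a family of Koch-type snowflakes. In the half-plane, pulling back the Laplacian by the Beurling--Ahlfors extension realizes any doubling measure on the line as the harmonic measure of an operator with matrix coefficients~\cite{BA,CFK}. These constructions are planar and are adapted to the particular boundary. They raise two questions. Does every rough boundary carry such an operator? And which measures can be harmonic measures at all? We are not aware of an earlier general answer in any dimension. The purpose of this paper is to answer both questions for uniform domains, for all $1<p<\infty$ and in metric measure spaces.

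\medskip

\noindent{\bf The setting:}
Fix $1<p<\infty$. Let $(\Om,d)$ be a locally compact, non-complete metric space that is uniform in its completion $Z$. Let $\mu$ be a doubling measure on $\Om$ that supports a $p$-Poincar\'e inequality on sub-Whitney balls. These are the hypotheses of~\cite{GKS}, except that $\Om$ and $\partial\Om:=Z\setminus\Om$ may each be bounded or unbounded. We assume that $L:=\diam\partial\Om$ is positive and write $d_\Om(x)=\dist(x,\partial\Om)$. For $x\in\Om$ we let $\xi_x$ be a nearest boundary point.

If $\Om$ is bounded we fix a pole $o\in\Om$, and otherwise we set $o=\infty$. A \emph{bounded density} is a measurable function $a$ on $\Om$ with $C^{-1}\le a\le C$ for some constant $C$. By a \emph{Green function} for $a$ we mean a positive solution $G$ of
\[
\dvg\big(a|\nabla G|^{p-2}\nabla G\big)=0\quad\text{in }\Om\setminus\{o\}
\]
that vanishes on $\partial\Om$. Its \emph{$p$-harmonic measure} is its Riesz measure on $\partial\Om$; see Definition~\ref{def:green}. For $p=2$ and bounded $\Om\subset\R^n$ this is, after normalization, the classical harmonic measure with pole $o$.

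For a measure $\nu$ on $\partial\Om$, a point $\xi\in\partial\Om$ and $0<r\le L$, we put
\begin{equation}\label{eq:delta}
\delta_\nu(\xi,r):=\left(\frac{r^p\,\nu(B(\xi,r))}{\mu(B(\xi,r))}\right)^{1/(p-1)}.
\end{equation}
We say that $\nu$ has \emph{codimension less than $p$} if it is a doubling Radon measure with support $\partial\Om$ and there are $C,\eps>0$ such that
\begin{equation}\label{eq:codim}
\delta_\nu(\xi,r)\le C\Big(\frac rR\Big)^{\eps}\delta_\nu(\xi,R)
\qquad\text{for all }\xi\in\partial\Om,\ 0<r\le R\le L.
\end{equation}
This includes the $\theta$-codimensional measures of~\cite{GKS}, for which $\nu(B(\xi,r))\approx r^{-\theta}\mu(B(\xi,r))$ with $\theta<p$. For $p=2$, the same condition is a standing hypothesis in~\cite{DFM}.

\medskip

Our main result says that each such measure is a $p$-harmonic measure, with equality and not only up to constants.

\begin{theorem}\label{thm:main}
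Let $\nu$ have codimension less than $p$. Then there are a continuous bounded density $a$ and a Green function $G$ for $a$ whose $p$-harmonic measure is $\nu$. Moreover,
\[
G(x)\approx\delta_\nu(\xi_x,d_\Om(x))
\]
for all $x\in\Om$ if $L=\infty$, and for all $x$ sufficiently close to $\partial\Om$ if $L<\infty$.
\end{theorem}

The hypothesis on $\nu$ is also necessary. Uniform $p$-fatness is the usual capacity density condition, recalled in Definition~\ref{def:fat}.

\begin{theorem}\label{thm:char}
The following are equivalent for a Radon measure $\nu$ on $\partial\Om$.
\begin{enumerate}
\item The measure $\nu$ has codimension less than $p$.
\item The boundary $\partial\Om$ is uniformly $p$-fat, and $\nu$ is the $p$-harmonic measure of a Green function for some bounded density.
\end{enumerate}
\end{theorem}

For linear equations in Euclidean space we obtain the following.

\begin{theorem}\label{thm:euclid}
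Let $\Om\subset\R^n$, $n\ge2$, be a uniform domain whose boundary is Ahlfors $s$-regular with $s>n-2$. Then there is a bounded density $a\in C^\infty(\Om)$, with $|\nabla a|\lesssim1/d_\Om$, such that the operator $\dvg(a\nabla)$ has these properties:
\begin{itemize}
\item its harmonic measure with pole $o$ is a constant multiple of $\Ha^s|_{\partial\Om}$,
\item its Green function is comparable to $d_\Om^{\,s+2-n}$ near $\partial\Om$,
\item if $\Om$ is bounded, its Dirichlet problem is solvable for data in $L^q(\Ha^s|_{\partial\Om})$, with nontangential maximal estimates, for every $1<q<\infty$.
\end{itemize}
\end{theorem}

No rectifiability or self-similarity is assumed. The restriction on $s$ is needed, since otherwise the boundary is polar. In Section~\ref{sec:dirichlet} we also show that scalar coefficients produce all the harmonic measures that symmetric matrices do, and that the harmonic measures on the two sides of a fractal interface can be made equal.

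The idea of the proof is to run a change of unknown backwards. If $G$ were the desired Green function, then $1/G$ would be the $p$-potential of $\nu$ for the weight $aG^{2(p-1)}$. Up to constants this weight is known in advance: it is $\delta^{2(p-1)}$, where $\delta(x)\approx\delta_\nu(\xi_x,d_\Om(x))$. We therefore transform $\mu$ into $m=\delta^{2(p-1)}\mu$, and let $V$ be the $p$-potential of $\nu$ in $(Z,d,m)$. In this space the Wolff potential of $\nu$ is a geometric series dominated by its smallest scale, which gives $V\approx1/\delta$. Then $G=1/V$ and $a=(\delta V)^{2(p-1)}$ solve the problem, after a modification near the pole.

For $p=2$ the passage from $G$ to $1/G$ is Doob's transform, whose use on uniform domains was developed in~\cite{GSC}. The closest precedent for our construction is due to David, Engelstein and Mayboroda~\cite{DEM}. They observed that for an Ahlfors regular set of dimension less than $n-2$, a negative power of its Newtonian potential is comparable to the distance and solves a degenerate equation. There the set is polar from the start, and the resulting coefficient is degenerate. Here the weight is what makes the boundary polar, and its degeneracy cancels the one introduced by the inversion. The analytic tool that we rely on is the potential estimate of Kilpel\"ainen and Mal\'y~\cite{KM}, in its metric form~\cite{BMS,Hara}.

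\section{Construction of the transformation of the measure}\label{sec:construction}

All balls are open balls of $Z$ with finite radius, and $\mu$ is extended by zero to $\partial\Om$. The space $Z$ is complete and doubling, hence proper. We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the points, radii and indices involved, and $A\approx B$ if also $B\lesssim A$. When $L=\infty$, the constants depend only on $p$ and on the constants in our hypotheses. When $L<\infty$, we also allow them to depend on $\Om$, $\mu$, $\nu$ and $o$.

That $\Om$ is \emph{uniform} means that there is $C_U\ge1$ with the following property. Any two points $x,y\in\Om$ are joined in $\Om$ by a curve of length at most $C_U\,d(x,y)$, and each point $z$ of this curve cuts it into two pieces, the shorter of which has length at most $C_U\,d_\Om(z)$. Following such a curve gives a constant $c_0>0$ such that, whenever $z\in Z$ and $0<r\le\diam\Om$, the ball $B(z,r)$ contains a ball of radius $c_0r$ on which $d_\Om\ge c_0r$. We call the latter a \emph{corkscrew ball}.

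We fix a Whitney cover of $\Om$ by balls $B_i=B(x_i,r_i)$ with $r_i=d_\Om(x_i)/10$, such that the balls $\frac15B_i$ are pairwise disjoint. The balls $2B_i$ have bounded overlap. Put $\Delta_i=B(\xi_{x_i},r_i)\cap\partial\Om$. For each integer $k$, the sets $\Delta_i$ with $2^{k-1}<r_i\le2^k$ have bounded overlap. Hence, if $\nu$ is doubling on $\partial\Om$ and $\alpha>0$ is fixed, then
\begin{equation}\label{eq:whitney-sum}
\sum_{i:\ B_i\cap B(\xi,r)\ne\emptyset,\ r_i\le t}r_i^\alpha\,\nu(\Delta_i)\lesssim t^\alpha\,\nu(B(\xi,r))
\qquad\text{for }\xi\in\partial\Om,\ 0<t\le r.
\end{equation}

From now until the end of Section~\ref{sec:transform}, $\nu$ is a fixed measure of codimension less than $p$. We abbreviate $\delta(\xi,r)=\delta_\nu(\xi,r)$ for $r\le L$, and set $\delta(\xi,r)=\delta(\xi,L)$ for $r>L$.

\medskip

\noindent{\bf Construction:}
Let $\{\psi_i\}$ be a partition of unity on $\Om$ such that $\psi_i$ is $C/r_i$-Lipschitz and supported in $2B_i$. We define
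\[
\delta(x):=\sum_i\delta(\xi_{x_i},r_i)\,\psi_i(x),\qquad
b:=\delta^{2(p-1)},\qquad dm:=b\,d\mu,
\]
with $m(\partial\Om)=0$. The metric is left unchanged.

\medskip

\noindent{\bf Basic properties:}
The next lemma collects what we need to know about $\delta$.

\begin{lemma}\label{lem:delta}
We have $\delta(x)\approx\delta(\xi_x,d_\Om(x))$ for $x\in\Om$, and the following hold.
\begin{enumerate}
\item If $d(x,y)\le d_\Om(x)/2$, then $\delta(y)\approx\delta(x)$.
\item Let $\xi\in\partial\Om$ and $x\in B(\xi,r)\cap\Om$. Then $\delta(x)\lesssim\delta(\xi,r)$, and the two are comparable if $d_\Om(x)\gtrsim\min\{r,L\}$. If $r\le L$, then
\[
\delta(x)\lesssim\big(d_\Om(x)/r\big)^\eps\,\delta(\xi,r).
\]
\item If $L<\infty$, then $\delta\lesssim1$ on $\Om$, and $\delta\approx1$ on $\{d_\Om\ge\rho\}$ for each fixed $\rho>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\mu$ and $\nu$ are doubling, $\delta(\xi,r)\approx\delta(\eta,t)$ whenever $r\approx t$ and $d(\xi,\eta)\lesssim r$. This gives the first assertion and~(1). In~(2) we have $d_\Om(x)<r$ and $d(\xi,\xi_x)<2r$. So we may replace $\xi$ by $\xi_x$ and apply~\eqref{eq:codim} and doubling. Finally, (3) follows from~(2), because $\delta(\xi,L)\approx1$ for all $\xi$ when $L<\infty$.
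\end{proof}

\section{Background related to metric measure spaces}\label{sec:background}

We refer to~\cite{BB} for minimal $p$-weak upper gradients $g_u$ and for the spaces $N^{1,p}$, $N^{1,p}_\loc$ and $N^{1,p}_0$. A measure $\lambda$ supports a \emph{$p$-Poincar\'e inequality} on a family of balls if there are $C,\tau\ge1$ such that
\[
\frac1{\lambda(B)}\int_B|u-u_B|\,d\lambda\le Cr\left(\frac1{\lambda(\tau B)}\int_{\tau B}g_u^p\,d\lambda\right)^{1/p}
\]
for all balls $B$ in the family and all $u\in N^{1,p}(\tau B)$, where $r$ is the radius of $B$. The \emph{sub-Whitney} balls are the balls $B(x,r)$ with $r\le d_\Om(x)/C'$, for some fixed $C'$.

The following result is~\cite[Theorem~4.4]{BS} combined with~\cite[Proposition~7.1]{AS}. As noted in~\cite[Section~6]{GKS}, its proof uses the Poincar\'e inequality only on sub-Whitney balls.

\begin{proposition}\label{prop:BS}
Let $\lambda$ be a doubling measure on the uniform domain $\Om$ that supports a $p$-Poincar\'e inequality on sub-Whitney balls. Extend it by zero to $\partial\Om$. Then $(Z,d,\lambda)$ is doubling and supports a $p$-Poincar\'e inequality on all balls.
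\end{proposition}

This applies to $\mu$. To speak of Riesz measures we need an equation, so we fix a Cheeger gradient~\cite{Che} on $(Z,d,\mu)$. This is a linear, local map $u\mapsto\nabla u$ that obeys the product and chain rules and takes values in a measurable field of finite-dimensional inner product spaces, with $|\nabla u|\approx g_u$. In $\R^n$ we take the usual gradient unless stated otherwise. We write $\A(X)=|X|^{p-2}X$.

Let $w$ be a weight that is locally bounded away from $0$ and $\infty$ in $\Om$, and suppose that $\lambda=w\mu$ satisfies the hypotheses of Proposition~\ref{prop:BS}. Since $\lambda$ and $\mu$ have the same null sets, $\nabla$ is also a Cheeger gradient on $(Z,d,\lambda)$. For an open set $U\subset Z$, a function $u\in N^{1,p}_\loc(U;\lambda)$ is a \emph{$w$-supersolution} if there is a nonnegative Radon measure $\sigma$, its \emph{Riesz measure}, such that
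\[
\int\A(\nabla u)\cdot\nabla\pip\,d\lambda=\int\pip\,d\sigma\qquad\text{for all }\pip\in\Lip_c(U).
\]
We always use its lower semicontinuous regularization. We call $u$ a \emph{$w$-subsolution} if $-u$ is a $w$-supersolution, and \emph{$w$-harmonic} if $\sigma=0$.

We will use the comparison principle, the Caccioppoli inequality, the Harnack inequality and interior H\"older estimates, together with the following standard facts; see~\cite{BB,BMS,KS}.

\begin{itemize}
\item[(F1)] If $v\ge0$ is a $w$-subsolution in $2B$ and $q>0$, then
\[
\esssup_Bv\le C_q\left(\frac1{\lambda(2B)}\int_{2B}v^q\,d\lambda\right)^{1/q}.
\]
\item[(F2)] If $B$ has radius $r<\frac13\diam Z$ and $v\in N^{1,p}_0(B;\lambda)$, then
\[
\int|v|^p\,d\lambda\lesssim r^p\int|\nabla v|^p\,d\lambda.
\]
A similar inequality, with a constant depending on the set, holds on every bounded open set whose complement has positive measure.
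\item[(F3)] A locally bounded sequence of $w$-harmonic functions has a subsequence that converges locally uniformly to a $w$-harmonic function, with convergence of the gradients in $L^p_\loc$.
\end{itemize}

The \emph{Wolff potential} of a measure $\sigma$ with respect to $\lambda$ is
\[
W^\sigma_\lambda(x,R):=\int_0^R\left(\frac{r^p\,\sigma(B(x,r))}{\lambda(B(x,r))}\right)^{1/(p-1)}\frac{dr}r.
\]
The next estimate is due to Kilpel\"ainen and Mal\'y~\cite{KM} in $\R^n$. For Cheeger supersolutions in metric spaces, see~\cite{BMS} and~\cite{Hara}.

\begin{proposition}\label{prop:wolff}
There are constants $C,\kappa\ge1$, depending only on $p$ and on the structural constants of $(Z,d,\lambda)$ and $\nabla$, with the following property. If $\kappa R<\diam Z$ and $u\ge0$ is a $w$-supersolution in $B(x,\kappa R)$ with Riesz measure $\sigma$, then
\[
C^{-1}\,W^\sigma_\lambda(x,R)\le u(x)\le C\Big(\inf_{B(x,R)}u+W^\sigma_\lambda(x,\kappa R)\Big).
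\]
\end{proposition}

We end this section with two definitions. We write $Z_o=Z\setminus\{o\}$ and $\Om_o=\Om\setminus\{o\}$, so that $Z_o=Z$ when $o=\infty$.

\begin{definition}\label{def:green}
Let $a$ be a bounded density. A \emph{Green function} for $a$ is a continuous function $G\in N^{1,p}_\loc(Z_o;\mu)$ that is positive and $a$-harmonic in $\Om_o$ and is zero on $\partial\Om$. Its \emph{$p$-harmonic measure} is the Radon measure $\omega$ on $\partial\Om$ for which
\begin{equation}\label{eq:riesz}
\int_\Om a\,\A(\nabla G)\cdot\nabla\pip\,d\mu=-\int_{\partial\Om}\pip\,d\omega\qquad\text{for all }\pip\in\Lip_c(Z_o).
\end{equation}
\end{definition}

The measure $\omega$ exists because $G$ is an $a$-subsolution in $Z_o$. This is seen by testing the equation with $\pip\min\{G/t,1\}$, for $\pip\ge0$, and letting $t\to0^+$. Multiplying $G$ by $t$ multiplies $\omega$ by $t^{p-1}$, and we do not impose a normalization. For $p\ne2$ this measure should not be confused with the non-additive set function of the same name that is defined by the Perron method.

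\begin{definition}\label{def:fat}
The boundary $\partial\Om$ is \emph{uniformly $p$-fat} if there is $r_0>0$, with $r_0=\infty$ when $L=\infty$, such that
\[
\int|\nabla\pip|^p\,d\mu\gtrsim\frac{\mu(B(\xi,r))}{r^p}
\]
whenever $\xi\in\partial\Om$, $0<r<r_0$, and $\pip\in\Lip_c(B(\xi,2r))$ satisfies $\pip\ge1$ on $\partial\Om\cap B(\xi,r)$.
\end{definition}

\section{Doubling property and Poincar\'e inequality for $m$}\label{sec:doubling}

In this section we check that the tools of Section~\ref{sec:background} are available for the weight $b$. We also record the identity that explains the choice of the exponent $2(p-1)$.

\begin{proposition}\label{prop:m}
The space $(Z,d,m)$ is doubling and supports a $p$-Poincar\'e inequality. Moreover,
\begin{equation}\label{eq:inversion}
\left(\frac{r^p\,\nu(B(\xi,r))}{m(B(\xi,r))}\right)^{1/(p-1)}\approx\frac1{\delta(\xi,r)}
\qquad\text{for }\xi\in\partial\Om,\ 0<r\le L.
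\end{equation}
\end{proposition}

\begin{proof}
Let $z\in Z$, let $\xi$ be a boundary point nearest to $z$, and let $r>0$ with $r\ge d_\Om(z)/4$. We claim that
\begin{equation}\label{eq:m-ball}
m(B(z,r))\approx\delta(\xi,r)^{2(p-1)}\mu(B(z,r)).
\end{equation}
The upper bound follows from Lemma~\ref{lem:delta}(2), since $B(z,r)\subset B(\xi,5r)$. For the lower bound, take a corkscrew ball in $B(z,\min\{r,\diam\Om\})$. Its $\mu$-measure is comparable to $\mu(B(z,r))$, and $\delta\approx\delta(\xi,r)$ on it by the same lemma. This proves the claim.

By~\eqref{eq:m-ball}, the doubling inequality for $m$ holds when $r\ge d_\Om(z)/4$. For smaller $r$ it holds because $b$ is comparable to a constant on $B(z,d_\Om(z)/2)$. For the same reason, $m$ inherits the Poincar\'e inequality from $\mu$ on sufficiently small sub-Whitney balls. Thus Proposition~\ref{prop:BS} applies to $m$. Finally, \eqref{eq:inversion} follows from~\eqref{eq:delta} and~\eqref{eq:m-ball}.
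\end{proof}

In particular, the Whitney balls with $r_i\le L$ satisfy
\begin{equation}\label{eq:m-whitney}
m(B_i)\approx\delta(x_i)^{p-1}\,r_i^p\,\nu(\Delta_i).
\end{equation}

\section{The potential of $\nu$ in the transformed space}\label{sec:potential}

The goal of this section is the following proposition. Let $\kappa$ be the constant of Proposition~\ref{prop:wolff} for $\lambda=m$. If $L=\infty$, we put $\rho=\infty$. If $L<\infty$, we fix $\rho>0$ so small that $5\kappa\rho\le L$ and the compact set
\[
K:=\{z\in Z:d_\Om(z)\le5\kappa\rho\}
\]
does not contain $o$. In both cases we write $\Om^\rho=\{x\in\Om:d_\Om(x)\le\rho\}$.

\begin{proposition}\label{prop:V}
There is a $b$-harmonic function $V$ in $\Om_o$ with the following properties.
\begin{enumerate}
\item We have $V\approx1/\delta$ on $\Om^\rho$, and $V$ is bounded from above on $\Om_o\setminus\Om^\rho$.
\item If $2B_i\subset\Om^\rho$, then
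\[
\int_{B_i}|\nabla V|^p\,dm\lesssim\frac{\nu(\Delta_i)}{\delta(x_i)}.
\]
\item The function $|\nabla V|^{p-1}$ is $m$-integrable on compact subsets of $Z_o$, and
\[
\int_\Om\A(\nabla V)\cdot\nabla\pip\,dm=\int_{\partial\Om}\pip\,d\nu\qquad\text{for all }\pip\in\Lip_c(Z_o).
\]
\end{enumerate}
\end{proposition}

The function $V$ will have infinite energy near $\partial\Om$, so we construct it by approximation. We first push $\nu$ slightly into the domain.

For each large integer $j$, let $\{\zeta_k\}$ be a maximal $2^{-j}$-separated subset of $\partial\Om$. Partition $\partial\Om$ into Borel sets $E_k\subset B(\zeta_k,2^{-j})$, let $P_k$ be a corkscrew ball in $B(\zeta_k,2^{-j})$, and define
\[
\nu_j:=\sum_k\frac{\nu(E_k)}{\mu(P_k)}\,\mu|_{P_k}.
\]
This measure is carried by $\{c_02^{-j}\le d_\Om\le2^{-j}\}$. It is obtained from $\nu$ by moving mass through distances less than $2^{1-j}$. Hence $\int\pip\,d\nu_j\to\int\pip\,d\nu$ for $\pip\in\Lip_c(Z)$. Uniformly in $j$, we have
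\begin{equation}\label{eq:nuj}
\frac{d\nu_j}{d\mu}\lesssim\frac{\delta^{p-1}}{d_\Om^{\,p}},\qquad
\nu_j(B(\xi,r))\lesssim\nu(B(\xi,r))\quad\text{for }\xi\in\partial\Om,\ r>0.
\end{equation}
The first estimate follows from~\eqref{eq:delta} and the bounded overlap of the balls $P_k$. In the second, the left-hand side vanishes if $r\le c_02^{-j}$, and otherwise it is at most $\nu(B(\xi,r+2^{1-j}))$.

\begin{lemma}\label{lem:W}
Let $x\in\Om$ with $4d_\Om(x)\le L$. Then
\[
W^{\nu_j}_m(x,R)\lesssim\frac1{\delta(x)}\qquad\text{for }0<R\le L.
\]
If $2^{1-j}\le d_\Om(x)$, then also $W^{\nu_j}_m(x,4d_\Om(x))\gtrsim1/\delta(x)$.
\end{lemma}

\begin{proof}
Write $t=d_\Om(x)$, $\xi=\xi_x$ and
\[
I(r)=\left(\frac{r^p\,\nu_j(B(x,r))}{m(B(x,r))}\right)^{1/(p-1)}.
\]
If $r<t/2$, then the first estimate in~\eqref{eq:nuj} and Lemma~\ref{lem:delta}(1) give
\[
I(r)\lesssim\Big(\frac rt\Big)^{p/(p-1)}\frac1{\delta(x)}.
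\]
If $t/2\le r\le L$, then $B(x,r)\subset B(\xi,3r)$. The second estimate in~\eqref{eq:nuj}, the doubling of $m$, and then~\eqref{eq:inversion} and~\eqref{eq:codim} give
\[
I(r)\lesssim\frac1{\delta(\xi,r)}\lesssim\Big(\frac tr\Big)^\eps\frac1{\delta(x)}.
\]
Integrating these two bounds against $dr/r$ proves the upper estimate.

If $2^{1-j}\le t$ and $3t\le r\le4t$, then $\nu_j(B(x,r))\ge\nu_j(B(\xi,2t))\ge\nu(B(\xi,t))$. So $I(r)\gtrsim1/\delta(x)$ for these $r$ by~\eqref{eq:inversion}, which proves the lower estimate.
\end{proof}

Next we define the approximate potentials. Fix $\xi_0\in\partial\Om$ and, for large $j$, let
\[
D_j:=\begin{cases}
\{z\in Z:d(z,o)>1/j\}&\text{if $\Om$ is bounded},\\
B(\xi_0,j)&\text{if $\Om$ is unbounded}.
\end{cases}
\]
These are bounded open sets that exhaust $Z_o$, and their complements have positive measure. Note that they are open in $Z$ and contain points of $\partial\Om$, where no boundary condition will be imposed.

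On $D_j$ the measure $\nu_j$ has a bounded density with respect to $m$. By~(F2) and the direct method, the functional $\frac1p\int|\nabla v|^p\,dm-\int v\,d\nu_j$ has a minimizer $V_j\ge0$ in $N^{1,p}_0(D_j;m)$, which we extend by zero. It satisfies
\begin{equation}\label{eq:Vj}
\int\A(\nabla V_j)\cdot\nabla\pip\,dm=\int\pip\,d\nu_j\qquad\text{for all }\pip\in N^{1,p}_0(D_j;m).
\end{equation}
Thus $V_j$ is a $b$-supersolution in $D_j$ with Riesz measure $\nu_j$. It is $b$-harmonic near any given compact subset of $\Om_o$ once $j$ is large.

The next two lemmas estimate $V_j$, first for unbounded and then for bounded boundaries.

\begin{lemma}\label{lem:unbounded}
Suppose that $L=\infty$. Then $V_j\lesssim1/\delta$ on $\Om\cap B(\xi_0,j/2)$. For each $x\in\Om$ we have $V_j(x)\gtrsim1/\delta(x)$ for all large $j$.
\end{lemma}

\begin{proof}
Let $x\in\Om\cap B(\xi_0,j/2)$ and $R=j/(2\kappa)$, so that $B(x,\kappa R)\subset D_j$. Put $t=\inf_{B(x,R)}V_j$. We apply~(F2) to $\min\{V_j,t\}$, and use the same function as a test function in~\eqref{eq:Vj}. Together with~\eqref{eq:nuj} this gives
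\[
t^p\,m(B(x,R))\lesssim j^p\int|\nabla\min\{V_j,t\}|^p\,dm\lesssim j^p\,t\,\nu(B(\xi_0,j)).
\]
Since $m(B(x,R))\approx m(B(\xi_0,j))$, it follows from~\eqref{eq:inversion} and Lemma~\ref{lem:delta}(2) that
\[
t\lesssim\frac1{\delta(\xi_0,j)}\lesssim\frac1{\delta(x)}.
\]
Both assertions now follow from Proposition~\ref{prop:wolff} and Lemma~\ref{lem:W}.
\end{proof}

\begin{lemma}\label{lem:bounded}
Suppose that $L<\infty$. There are constants $c_j$ such that the following hold for large $j$, with bounds independent of $j$.
\begin{enumerate}
\item We have $0\le V_j-c_j\lesssim1/\delta$ on $\Om^\rho$.
\item For each $x\in\Om^\rho$ we have $V_j(x)-c_j\gtrsim1/\delta(x)$ once $2^{1-j}\le d_\Om(x)$.
\item The functions $V_j-c_j$ are bounded from above on $\Om\setminus\Om^\rho$, and bounded from below on each compact subset of $Z_o$.
\end{enumerate}
\end{lemma}

\begin{proof}
Testing~\eqref{eq:Vj} with truncations of the nonnegative function $V_j$ gives
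\begin{equation}\label{eq:levels}
\int_{\{k<V_j<k+t\}}|\nabla V_j|^p\,dm\le t\,\nu(\partial\Om)\qquad\text{for all }k\in\R,\ t>0.
\end{equation}
Let $c_j$ be a median of $V_j$ on the ball $B(\xi_0,L)$ with respect to $m$. Each of the two functions $\min\{(V_j-c_j)_\pm,t\}$ vanishes on at least half of this ball. So for any ball $B\supset B(\xi_0,L)$, the Poincar\'e inequality in its $(p,p)$ form and~\eqref{eq:levels} yield
\begin{equation}\label{eq:weak}
m(\{z\in B:|V_j(z)-c_j|>t\})\le C_B\,t^{1-p}\qquad\text{for all }t>0.
\end{equation}
Consequently the integrals $\int_B|V_j-c_j|^q\,dm$ are bounded for each fixed $0<q<p-1$.

The function $(c_j-V_j)_+$ is a $b$-subsolution in $D_j$. By~(F1), the functions $V_j-c_j$ are therefore bounded from below on each compact subset of $Z_o$. After subtracting a fixed constant from all the $c_j$, we may assume that $V_j-c_j\ge0$ on $K$. The estimate~\eqref{eq:weak} continues to hold for large $t$.

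Let $x\in\Om^\rho$. Then $B(x,4\kappa\rho)\subset K\subset D_j$. The measure $m(B(x,4\rho))$ is bounded from below independently of $x$, so~\eqref{eq:weak} and Lemma~\ref{lem:delta}(3) give
\[
\inf_{B(x,4\rho)}(V_j-c_j)\lesssim1\lesssim\frac1{\delta(x)}.
\]
Now Proposition~\ref{prop:wolff} with $R=4\rho$, together with Lemma~\ref{lem:W}, proves~(1) and~(2).

It remains to prove the upper bound in~(3). Let $k$ be larger than the maximum of $V_j$ on the compact set $\{d_\Om=\rho\}$, near which $V_j$ is continuous. The function $\pip=(V_j-k)_+\chi_{\{d_\Om>\rho\}}$ belongs to $N^{1,p}_0(D_j;m)$ and vanishes on the support of $\nu_j$. By~\eqref{eq:Vj} we have $\int|\nabla\pip|^p\,dm=0$, and so $\pip=0$ by~(F2). Thus the upper bound on $\{d_\Om=\rho\}$ given by~(1) extends to $\Om\setminus\Om^\rho$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:V}]
When $L=\infty$, we put $c_j=0$. By Lemmas~\ref{lem:unbounded} and~\ref{lem:bounded} and by~(F3), a subsequence of $V_j-c_j$ converges locally uniformly in $\Om_o$ to a $b$-harmonic function $V$. The gradients converge in $L^p_\loc(\Om_o)$. The same two lemmas give property~(1).

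Let $2B_i\subset\Om^\rho$; if $L=\infty$, assume also that $2B_i\subset B(\xi_0,j/2)$. Then $0\le V_j-c_j\lesssim1/\delta(x_i)$ on $2B_i$. Let $\eta$ be a $C/r_i$-Lipschitz cutoff function with values in $[0,1]$, supported in $2B_i$ and equal to $1$ on $B_i$. Testing~\eqref{eq:Vj} with $\eta^p(V_j-c_j)$ and using Young's inequality, we obtain
\begin{equation}\label{eq:cacc}
\int_{B_i}|\nabla V_j|^p\,dm\lesssim\frac{m(B_i)}{r_i^p\,\delta(x_i)^p}+\frac{\nu_j(2B_i)}{\delta(x_i)}\lesssim\frac{\nu(\Delta_i)}{\delta(x_i)},
\end{equation}
where the last step uses~\eqref{eq:m-whitney} and~\eqref{eq:nuj}. Letting $j\to\infty$ gives property~(2).

By H\"older's inequality, \eqref{eq:cacc} and~\eqref{eq:m-whitney},
\[
\int_{B_i}|\nabla V_j|^{p-1}\,dm\lesssim r_i\,\nu(\Delta_i).
\]
We sum this over Whitney balls by means of~\eqref{eq:whitney-sum}. For each fixed $r>0$, all small $t>0$, and all $j\ge j_0(r)$, we get
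\begin{equation}\label{eq:layer}
\int_{B(\xi_0,r)\cap\{d_\Om<t\}}|\nabla V_j|^{p-1}\,dm\lesssim t\,\nu(B(\xi_0,r)).
\end{equation}
By Fatou's lemma, the same bound holds for $V$.

Finally, let $\pip\in\Lip_c(Z_o)$. It is admissible in~\eqref{eq:Vj} for large $j$, and the right-hand side of~\eqref{eq:Vj} tends to $\int\pip\,d\nu$. On the left-hand side, the integral over $\{d_\Om\ge t\}$ converges to the corresponding integral for $V$. By~\eqref{eq:layer}, the remaining part is $O(t)$ uniformly in $j$. Letting $j\to\infty$ and then $t\to0^+$ proves property~(3).
\end{proof}

\section{Transformation of potentials}\label{sec:transform}

We now return from the transformed measure $m$ to the original measure $\mu$. Let $V$ be as in Proposition~\ref{prop:V}, and let $\Phi$ be a smooth function with $\Phi'<0$, defined on an interval containing the range of $V$. Put
\begin{equation}\label{eq:aG}
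G:=\Phi(V),\qquad a:=\frac{b}{|\Phi'(V)|^{p-1}}.
\end{equation}
By the chain rule and the homogeneity of $\A$,
\begin{equation}\label{eq:flux}
a\,\A(\nabla G)=-\,b\,\A(\nabla V)\qquad\text{almost everywhere in }\Om_o.
\end{equation}
Thus the flux is the same, up to sign, for every choice of $\Phi$. We choose $\Phi$ so that $a$ is bounded away from zero and infinity.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $L=\infty$, take $\Phi(t)=1/t$. Then Proposition~\ref{prop:V}(1) gives
\[
a=(\delta V)^{2(p-1)}\approx1,\qquad G\approx\delta\qquad\text{in }\Om.
\]

If $L<\infty$, choose $t_0\ge1$ so that $V\le t_0/2$ on $\Om_o\setminus\Om^\rho$. Let $h$ be a smooth positive function on $\R$ that is constant on $(-\infty,t_0/2]$ and equals $t^{-2}$ for $t\ge t_0$. Put $\Phi(t)=\int_t^\infty h$. Then $\Phi>0$ and $|\Phi'(t)|\approx\max\{t,t_0\}^{-2}$, while $\Phi(t)\approx1/\max\{t,t_0\}$ for $t\ge0$. Proposition~\ref{prop:V}(1) and Lemma~\ref{lem:delta}(3) show that $\max\{V,t_0\}\approx1/\delta$ throughout $\Om_o$. Hence
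\[
a\approx\big(\delta\max\{V,t_0\}\big)^{2(p-1)}\approx1\quad\text{in }\Om_o,\qquad G\approx\delta\quad\text{in }\Om^\rho.
\]
Outside $\Om^\rho$ the function $a$ is a constant multiple of $b$, so it extends continuously to the pole if the pole is finite.

In both cases $a$ is a continuous bounded density. By~\eqref{eq:flux}, the function $G$ is positive and $a$-harmonic in $\Om_o$. By Lemma~\ref{lem:delta}(2), it extends continuously by zero to $\partial\Om$.

On $\Om^\rho$ we have $|\nabla G|\approx\delta^2|\nabla V|$. So if $2B_i\subset\Om^\rho$, then Proposition~\ref{prop:V}(2) gives
\[
\int_{B_i}|\nabla G|^p\,d\mu\approx\delta(x_i)^2\int_{B_i}|\nabla V|^p\,dm\lesssim\delta(x_i)\,\nu(\Delta_i).
\]
We sum this using Lemma~\ref{lem:delta}(2) and~\eqref{eq:whitney-sum} with $\alpha=\eps$, and find that
\begin{equation}\label{eq:G-energy}
\int_{B(\xi,r)\cap\Om}|\nabla G|^p\,d\mu\lesssim\delta(\xi,r)\,\nu(B(\xi,r))\qquad\text{for }\xi\in\partial\Om,\ 0<r\le\rho/2.
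\end{equation}
The functions $(G-t)_+$ vanish near $\partial\Om$. By~\eqref{eq:G-energy} they converge in $N^{1,p}_\loc(Z_o;\mu)$ as $t\to0^+$, and so $G$ belongs to this space.

Thus $G$ is a Green function for $a$. Finally, \eqref{eq:flux} and Proposition~\ref{prop:V}(3) say precisely that~\eqref{eq:riesz} holds with $\omega=\nu$.
\end{proof}

\section{Necessity of the codimension condition}\label{sec:necessity}

In this section we prove Theorem~\ref{thm:char}. The implication from (2) to (1) rests on a two-sided estimate for the Riesz measure. In $\R^n$ this estimate is well known, see for example~\cite{EL}. We include a proof for our setting.

Suppose that $\partial\Om$ is uniformly $p$-fat, that $a$ is a bounded density, and that $G$ is a Green function for $a$ with $p$-harmonic measure $\omega$. Put
\[
M(\xi,r):=\sup_{B(\xi,r)}G.
\]
We use two standard boundary estimates. They hold for all $\xi\in\partial\Om$ and $0<r\le R<r_1$, where $r_1=\infty$ if $L=\infty$ and $r_1$ is a small positive number otherwise. The first is the boundary H\"older estimate for uniformly fat sets~\cite[Section~5]{BMS}: for some $\gamma>0$,
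\begin{equation}\label{eq:holder}
M(\xi,r)\lesssim(r/R)^\gamma M(\xi,R).
\end{equation}
The second is the Carleson estimate~\cite{AS}, combined with the Harnack inequality along uniform curves. If $y$ is the center of a corkscrew ball in $B(\xi,r)$, then
\begin{equation}\label{eq:carleson}
M(\xi,4r)\approx M(\xi,r)\approx G(y).
\end{equation}

\begin{proposition}\label{prop:riesz-est}
For $\xi\in\partial\Om$ and $0<r<r_1$ we have
\[
\omega(B(\xi,r))\approx M(\xi,r)^{p-1}\,\frac{\mu(B(\xi,r))}{r^p}.
\]
\end{proposition}

\begin{proof}
Write $B=B(\xi,r)$, $M=M(\xi,r)$ and $E=M^p\mu(B)/r^p$. Since $G$ is a subsolution in $Z_o$, the Caccioppoli inequality and~\eqref{eq:carleson} give $\int_{2B}|\nabla G|^p\,d\mu\lesssim E$. Using in~\eqref{eq:riesz} a $C/r$-Lipschitz cutoff function that equals $1$ on $B$ and is supported in $2B$, we get $\omega(B)\lesssim E/M$. This is the upper bound.

For the lower bound, let $H$ be the $a$-harmonic function in the ball $B$ of $Z$ with $H-G\in N^{1,p}_0(B)$. Then
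\[
G\le H\le M\quad\text{in }B,\qquad\int_B|\nabla H|^p\,d\mu\lesssim E.
\]
The Harnack inequality for $H$ in $(Z,d,a\mu)$ and~\eqref{eq:carleson} give a constant $c>0$ such that $H\ge2cM$ on a ball $B(\xi,\tau r)$, where $\tau>0$ is a fixed constant. By~\eqref{eq:holder}, we may decrease $\tau$ so that also $G\le cM$ on this ball. Then~(F2) yields
\[
\int_B|\nabla(H-G)|^p\,d\mu\gtrsim E.
\]
It follows that
\[
E\lesssim\int_B(|\nabla H|+|\nabla G|)^{p-2}|\nabla(H-G)|^2\,d\mu.
\]
This is immediate for $p\ge2$. For $p<2$ it follows from H\"older's inequality and the upper bounds on the energies of $H$ and $G$.

The monotonicity of $\A$ and the equation for $H$ now give
\begin{align*}
E&\lesssim\int_Ba\,\big(\A(\nabla H)-\A(\nabla G)\big)\cdot\nabla(H-G)\,d\mu\\
&=-\int_Ba\,\A(\nabla G)\cdot\nabla(H-G)\,d\mu\le M\,\omega(B).
\end{align*}
In the last step we used~\eqref{eq:riesz} and approximated $H-G$ by functions in $\Lip_c(B)$ with values in $[0,M]$.
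\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Assume~(2). Proposition~\ref{prop:riesz-est} says that $\delta_\nu(\xi,r)\approx M(\xi,r)$ for $r<r_1$. So at these scales $\nu$ is doubling by~\eqref{eq:carleson}, and it satisfies~\eqref{eq:codim} by~\eqref{eq:holder}. If $L<\infty$, then $\nu$ is finite, and $\nu(B(\xi,r_1/2))$ is bounded from below by compactness. Hence both properties extend to all scales up to $L$, and (1) holds.

Assume~(1), and let $a$ and $G$ be given by Theorem~\ref{thm:main}. It only remains to check fatness. Let $r<\rho/4$ and $B=B(\xi,r)$, and let $\pip$ be as in Definition~\ref{def:fat}. We may assume that $\pip\ge0$. By~\eqref{eq:riesz}, H\"older's inequality and~\eqref{eq:G-energy},
\[
\nu(B)\le\int\pip\,d\nu\lesssim\big(\delta_\nu(\xi,r)\,\nu(B)\big)^{1-1/p}\left(\int|\nabla\pip|^p\,d\mu\right)^{1/p}.
\]
Hence $\int|\nabla\pip|^p\,d\mu\gtrsim\nu(B)/\delta_\nu(\xi,r)^{p-1}=\mu(B)/r^p$.
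\end{proof}

\begin{remark}\label{rem:cdc}
For a uniform domain in $\R^n$, fatness in Theorem~\ref{thm:char} may be replaced by the usual capacity density condition for $\R^n\setminus\Om$. Indeed, that condition implies~\eqref{eq:holder}, and the last computation applies to the restriction to $\overline\Om$ of any Euclidean test function.
\end{remark}

\section{Effect on the Dirichlet problem}\label{sec:dirichlet}

We now apply the above results. A uniform domain $\Om\subset\R^n$ with Lebesgue measure satisfies our standing assumptions. There $\mu(B(\xi,r))\approx r^n$ for $r\le L$, and~\eqref{eq:codim} amounts to
\begin{equation}\label{eq:euclid-codim}
\frac{\nu(B(\xi,r))}{\nu(B(\xi,R))}\lesssim\Big(\frac rR\Big)^{n-p+\eps}\qquad\text{for some }\eps>0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
Take $p=2$, and let $\nu$ be $\Ha^s|_{\partial\Om}$, normalized to have mass one if $L<\infty$. Then $\delta_\nu(\xi,r)\approx r^{s+2-n}$, so $\nu$ has codimension less than $2$. We apply Theorem~\ref{thm:main}, using a smooth partition of unity in Section~\ref{sec:construction}. This gives the first two listed properties.

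The weight $b$ is smooth and satisfies $|\nabla^kb|\lesssim b/d_\Om^{\,k}$ for each $k$. By interior Schauder estimates on Whitney balls, $V$ is smooth in $\Om_o$ and $|\nabla V|\lesssim V/d_\Om$ on $\Om^\rho$. Outside $\Om^\rho$ the density $a$ is a constant multiple of $b$. So~\eqref{eq:aG} shows that $a\in C^\infty(\Om)$ and $|\nabla a|\lesssim1/d_\Om$.

Suppose now that $\Om$ is bounded. By B\^ocher's theorem and the maximum principle, $G$ is a constant multiple of the classical Green function of $\dvg(a\nabla)$ with pole $o$. The constant is $1$, since $\nu$ has mass one. Hence $\nu$ is the classical harmonic measure $\omega^o$.

By Remark~\ref{rem:cdc}, $\Om$ satisfies the capacity density condition. For such uniform domains and any uniformly elliptic operator, the following is known; see~\cite{JK} for the argument and~\cite{AHMT,DFM} for this generality. If $f\in L^1(\omega^o)$, then the solution $u(x)=\int f\,d\omega^x$ converges nontangentially to $f$ at $\omega^o$-almost every boundary point. Moreover, its nontangential maximal function $Nu$ is bounded by a constant times the Hardy--Littlewood maximal function of $f$ with respect to $\omega^o$. Since $\omega^o=\nu$, we conclude that
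\[
\|Nu\|_{L^q(\nu)}\le C_q\,\|f\|_{L^q(\nu)}\qquad\text{for }1<q<\infty.\qedhere
\]
\end{proof}

\begin{remark}
When $s=n-1$ and $n\ge3$, the main theorem of~\cite{HMMTZ} deduces uniform rectifiability of $\partial\Om$ from $A_\infty$ harmonic measure. It assumes the bound $|\nabla a|\lesssim1/d_\Om$ together with a Carleson measure condition on $|\nabla a|^2d_\Om$. Theorem~\ref{thm:euclid} shows that without the Carleson condition nothing can be deduced about the boundary.
\end{remark}

\begin{remark}
In the situation of~\cite{GKS}, the measure $a\mu$ satisfies the same hypotheses as $\mu$ and leads to the same Besov class of boundary data. What Theorem~\ref{thm:main} adds is that the measure $\nu$ defining this class is then also the $p$-harmonic measure with pole at infinity.
\end{remark}

The first condition in Theorem~\ref{thm:char} does not involve the inner products used to define $\A$. This has the following consequence.

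\begin{corollary}\label{cor:isotropic}
Let $\Om\subset\R^n$ be a uniform domain with uniformly $p$-fat boundary, and let $A(x)$ be a measurable, bounded, symmetric and uniformly elliptic matrix. Then the $p$-harmonic measure of any Green function of
\[
\dvg\big((A\nabla u\cdot\nabla u)^{(p-2)/2}A\nabla u\big)
\]
is also the $p$-harmonic measure of a Green function of $\dvg(a|\nabla u|^{p-2}\nabla u)$, for some scalar bounded density $a$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:char} with the inner products $A(x)X\cdot Y$, and then apply Theorem~\ref{thm:main} with the Euclidean inner product.
\end{proof}

Since the measure is prescribed exactly, Green functions can be glued across a common boundary.

\begin{corollary}\label{cor:two-sided}
Suppose that $\R^n$ is the disjoint union of two uniform domains $\Om^+$, $\Om^-$ and their common boundary $\Gamma$. Let $\nu$ be a measure on $\Gamma$ of codimension less than $p$. Then there are a bounded density $a$ on $\R^n$ and Green functions $G^\pm$ in $\Om^\pm$ whose $p$-harmonic measures are both equal to $\nu$. Extend $G^\pm$ by zero. Then $u=G^+-G^-$ solves
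\[
\dvg(a|\nabla u|^{p-2}\nabla u)=0
\]
in $\R^n$ away from the finite pole, if there is one, and the zero set of $u$ is $\Gamma$.
\end{corollary}

\begin{proof}
By~\eqref{eq:euclid-codim}, the condition on $\nu$ is the same for both domains, so we may apply Theorem~\ref{thm:main} in each. The corkscrew property implies that $\Gamma$ has Lebesgue measure zero. The truncation argument following~\eqref{eq:G-energy} shows that the zero extensions of $G^\pm$ are in $W^{1,p}_\loc$ away from the poles. Subtracting the two identities~\eqref{eq:riesz} gives the equation for $u$.
\end{proof}

If the weight is allowed to degenerate at the boundary, then doubling is the only condition needed. We return to the general setting.

\begin{corollary}\label{cor:degenerate}
Let $\nu$ be any doubling measure with support $\partial\Om$. Then there is a weight $w$ such that $(Z,d,w\mu)$ is doubling and supports a $p$-Poincar\'e inequality, and such that $\nu$ is the $p$-harmonic measure of a Green function $G$ in this space. Moreover, $G\approx d_\Om$ near $\partial\Om$.
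\end{corollary}

\begin{proof}
Put
\[
w_0:=\sum_i\frac{t_i\,\nu(B(\xi_{x_i},t_i))}{\mu(B(\xi_{x_i},t_i))}\,\psi_i,\qquad\text{where }t_i=\min\{r_i,L\}.
\]
This weight is comparable to a constant on each sub-Whitney ball, and also on $\{d_\Om\ge L\}$. By~\eqref{eq:whitney-sum} with $\alpha=1$ and the corkscrew property,
\[
(w_0\mu)(B(\xi,r))\approx r\,\nu(B(\xi,r))\qquad\text{for }\xi\in\partial\Om,\ 0<r\le L.
\]
If $L<\infty$ and $r>L$, then the left-hand side is comparable to $\mu(B(\xi,r))$. As in the proof of Proposition~\ref{prop:m}, it follows that $w_0\mu$ satisfies our standing assumptions. With respect to $w_0\mu$ we have $\delta_\nu(\xi,r)\approx r$. Apply Theorem~\ref{thm:main} to $w_0\mu$, and let $w=aw_0$.
\end{proof}

\section{Some illustrative examples}

We close with three examples.

\begin{example}
Let $\Om=\R^{n-1}\times(0,\infty)$. If $\nu$ is Lebesgue measure on the boundary and we take $\delta(x)=x_n$, then $V=1/x_n$, $G=x_n$ and $a=1$.

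In general, the $p$-harmonic measures of bounded densities on the half-space are exactly the doubling measures on $\R^{n-1}$ that satisfy~\eqref{eq:euclid-codim}. For $p\ge n$ this condition follows from reverse doubling, so every doubling measure occurs. For $n=p=2$ this is the realization of doubling measures in~\cite{BA,CFK}, now with a scalar coefficient. For $p=2$ and $n\ge3$, the doubling measures $|\xi|^{-\alpha}\,d\xi$, $\alpha<n-1$, are harmonic measures precisely when $\alpha<1$.
\end{example}

\begin{example}
Let $\Om=\R^2\setminus(F\times F)$, where $F$ is the ternary Cantor set. This is one of the domains considered in~\cite{GKS}. Its boundary is Ahlfors regular of dimension $s=2\log2/\log3>1$. Hence the harmonic measure of the Laplacian is singular with respect to $\Ha^s$~\cite{JW}. On the other hand, $\Ha^s$ has codimension $2-s<1$. So for every $p>1$ there is a bounded density whose $p$-harmonic measure with pole at infinity is $\Ha^s|_{F\times F}$.
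\end{example}

\begin{example}
Let $\Gamma$ be the von Koch snowflake curve and $s=\log4/\log3$. Both complementary domains are uniform. By Corollary~\ref{cor:two-sided} with $p=2$, there is a bounded density on $\R^2$ for which the interior and exterior harmonic measures are both the normalized measure $\Ha^s|_\Gamma$. The curve $\Gamma$ is then the zero set of a solution of $\dvg(a\nabla u)=0$ in a neighborhood of $\Gamma$.

The same conclusion holds in $\R^n$ for any Ahlfors regular interface of dimension $s\ge n-1$ between two uniform domains.
\end{example}

\end{document}
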